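\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\LL}{\mathfrak L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\epsilon}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]

\begin{document}
\title{The Nash--Tognoli theorem for Lagrangian\\ and Legendrian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every closed Lagrangian submanifold of $\RR^{2n}$ can be moved, by an arbitrarily small Hamiltonian isotopy, onto a nonsingular real algebraic subset of $\RR^{2n}$. The proof combines an algebraic correction of nearly Lagrangian submanifolds with a construction of real algebraic generators for the unoriented Lagrangian bordism ring. As an application we obtain the same statement for closed Legendrian submanifolds of $\RR^{2n+1}$.
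\end{abstract}

\tableofcontents

\section{Introduction}\label{s1}

In 1952 John Nash [Na] proved that a closed connected submanifold of $\RR^N$ of dimension less than $N/2$ can be perturbed to a component of a real algebraic set. He conjectured that both the extra components and the restriction on the dimension can be dispensed with. Tognoli [To] removed the extra components. Akbulut and King [AK] did so in every codimension at the price of passing to $\RR^{N+1}$, and Banecki [Ba] has recently shown that one can stay in $\RR^N$.

In this paper we solve the symplectic version of Nash's problem: we approximate a \emph{Lagrangian} submanifold of $\RR^{2n}$ by \emph{Lagrangian} algebraic sets in its Hamiltonian isotopy class. Being Lagrangian is a system of nonlinear partial differential equations. It is destroyed by the Weierstrass approximation on which the results above rest, and the usual way to restore it, Moser's method, integrates a vector field and so destroys algebraicity.

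Some Lagrangian submanifolds, such as products of circles, are algebraic. Since Hamiltonian diffeomorphisms can be approximated by polynomial ones [Tu], the approximation is possible in the Hamiltonian isotopy class of each such example. We know of no earlier result that applies to an arbitrary class, even if extra components are allowed.

Below we recall the smooth theorem, state our results and describe the construction.

\subsection{Algebraic approximation of smooth submanifolds}\label{s11}

We follow the terminology of [BCR]. A \emph{real algebraic set} is the common zero set of some polynomials on $\RR^N$. It is \emph{nonsingular} of dimension $d$ if its Zariski closure in $\CC^N$ is smooth of dimension $d$ at every real point. A compact nonsingular real algebraic set will be called an \emph{algebraic manifold}.

A function is \emph{regular} on a set if it is a quotient of polynomials whose denominator has no zero there. A subbundle of a trivial Euclidean bundle is \emph{algebraic} if the orthogonal projection onto it is regular.

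\medskip\noindent
\textbf{Theorem [Banecki] } \textit{Let $M\subset\RR^N$ be a closed submanifold. Every $C^\infty$-neighborhood of the inclusion contains an embedding whose image is a nonsingular real algebraic set.}
\medskip

We will not use this theorem, but we will borrow several ideas from the papers quoted above.

\subsection{Algebraic approximation of Lagrangian submanifolds}\label{s12}

Write points of $\RR^{2n}=\CC^n$ as $y=(q,p)=q+ip$, and put $\lambda=p\cdot dq$ and $\omega=d\lambda$.

\begin{Thm}[Main Theorem]\label{main}
Let $L\subset(\RR^{2n},\omega)$ be a closed Lagrangian submanifold. Then there are arbitrarily $C^\infty$-small, compactly supported Hamiltonian isotopies which carry $L$ onto a nonsingular real algebraic subset of $\RR^{2n}$.
\end{Thm}

\noindent\textbf{Remark:} i) The resulting submanifold is the whole real zero set of its equations.\\
ii) Nothing is assumed on the orientability, the Maslov class or the symplectic area class of $L$.

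\medskip
The same construction gives the contact analogue.

\begin{Thm}\label{leg}
Let $\Lambda\subset(\RR^{2n+1},\ker(dz-\lambda))$ be a closed Legendrian submanifold. Every $C^\infty$-neighborhood of the inclusion contains a Legendrian embedding whose image is a nonsingular real algebraic set.
\end{Thm}

Both theorems will be deduced from a statement about maps. Let $y:L\to\RR^{2n}$ be a Lagrangian immersion of a closed manifold. We say that $y$ \emph{can be approximated} by Lagrangian immersions of a given class if every $C^\infty$-neighborhood of $y$ contains a map $y'\circ\varphi$, where $y':X\to\RR^{2n}$ belongs to the class, $\varphi:L\to X$ is a diffeomorphism, and $(y'\circ\varphi)^*\lambda-y^*\lambda$ is exact.

\begin{Thm}\label{param}
Every Lagrangian immersion $y:L\to\RR^{2n}$ of a closed manifold can be approximated by regular Lagrangian immersions $y'$ of algebraic manifolds. If $y^*\lambda$ is exact, one can arrange that $y'^*\lambda$ has a regular primitive.
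\end{Thm}

\subsection{Outline of the proof of the Main Theorem}\label{s13}

\noindent$\bullet$ \textbf{PART I } An algebraic approximation of a Lagrangian immersion is nearly Lagrangian. If we displace it along a transverse family of affine Lagrangian planes, the condition to become Lagrangian is a \emph{quadratic equation} for the displacement, and contains no derivative of it. The small solution gives a Lagrangian component of an algebraic set.

The other solutions give unwanted components. As in Tognoli's proof, we apply the construction to the double of a bordism and cut with a hyperplane. This proves Theorem \ref{param} for every Lagrangian immersion which is bordant to a regular one.

\medskip
\noindent$\bullet$ \textbf{PART II } So we need regular representatives of all Lagrangian bordism classes. The bordism ring has one generator in each odd dimension $n\ne2^k-1$. The $h$-principle represents these generators by smooth Lagrangian immersions, but says nothing about regular ones. We construct them as bundles with fiber $SU(3)/SO(3)$.

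To place such a bundle in $\RR^{2n}$ we need a regular symplectic map from a neighborhood of the zero section in $T^*B\times\RR^4$ to $\RR^{2n}$, for a suitable $B$ of dimension $n-2$. Such maps are easy to write down on $T^*B\times\RR^{2r}$ when $r\ge\dim B$. We reach $r=2$ by taking for $B$ a product of manifolds of dimensions $2,4,8,\dots$, so that each factor makes room for the next.

\medskip
\noindent$\bullet$ \textbf{PART III } The Zariski closure of the image of a regular embedding can still contain extra real points, and can be singular along the image. We make the set of bad points finite by a Lagrangian perturbation, and then send it to infinity by a birational symplectic map.

\subsection{Structure of the paper and conventions}\label{s14}

Sections \ref{s2}--\ref{s4} contain Part I, Section \ref{s5} and the appendix contain Part II, and Section \ref{s6} contains Part III. The Main Theorem is deduced in Section \ref{s7} and commented on in Section \ref{s8}. Theorem \ref{leg} is proved in Section \ref{s9}.

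A \emph{variety} $V$ is a complex affine variety defined over $\RR$, with real locus $V(\RR)$. Its \emph{coordinate ring} is the real one, and morphisms are defined over $\RR$. A morphism of affine varieties is finite if and only if it is proper for the Euclidean topology.

A \emph{splitting} is a system of linear Darboux coordinates on $\RR^{2n}$, again written $(q,p)$. Changing the splitting, or applying a polynomial symplectic automorphism, changes $\lambda$ by the differential of a polynomial.

\section{Deformations of regular Lagrangian immersions}\label{s2}

In this section $V$ is an $n$-dimensional variety with coordinate ring $A$, and $X\subset V(\RR)$ is a compact open subset along which $V$ is smooth of dimension $n$. By the Weierstrass theorem $A$ is dense in $C^\infty(X)$. We show that a part of $X$ can be translated while a given subvariety stays fixed.

\begin{Prop}\label{translate}
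Let $X=X_0\sqcup X_1$ with $X_0,X_1$ closed. Let $y\in A^{2n}$ be a Lagrangian immersion on $X$, let $f\in A$ have no zero on $X_1$, and let $c\in\RR^{2n}$. Then the immersion equal to $y$ on $X_0$ and to $y+c$ on $X_1$ can be approximated by Lagrangian immersions $y'$ of $X$ such that
$$y'\in y+fA^{2n}\qquad\text{and}\qquad y'^*\lambda-y^*\lambda\in dA,$$
the reparametrization being the identity on $X_0$. If $y:V\to\CC^{2n}$ is finite, $y'$ can be chosen finite.
\end{Prop}

Let $u$ be a smooth Lagrangian immersion. Choose a splitting, write $u=(q,p)$, and choose a function $h$ supported in the open set where $q$ is a local diffeomorphism. Define $v$ by $v\cdot dq=dh$ on that set and by $v=0$ elsewhere. We call the passage from $(q,p)$ to $(q,p+v)$ a \emph{move}.

\begin{Lem}\label{moves}
If $u$ is a Lagrangian immersion of a closed manifold, then a reparametrization of $u+c$ is obtained from $u$ by finitely many moves.
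\end{Lem}
\begin{proof}
Moves are compatible with translations and reparametrizations, so we may assume that $c$ is small. By [We], $u$ extends to a symplectic immersion $\Psi$ of a neighborhood of the zero section of the cotangent bundle. Since $(u+c)^*\lambda-u^*\lambda$ is exact, a reparametrization of $u+c$ has the form $\Psi\circ dS$, where $S\to0$ in $C^\infty$ as $c\to0$.

Fix a finite partition of unity $\{\chi_i\}$ such that $\chi_i$ is supported in the interior of a closed ball $B_i$ on which $q\circ u$ is an embedding for some splitting. Put $u_i=\Psi\circ d(\sum_{j\le i}\chi_jS)$. The maps $u_{i-1}$ and $u_i$ agree outside the support of $\chi_i$. For small $c$ both $q\circ u_{i-1}$ and $q\circ u_i$ embed $B_i$, necessarily with the same image.

After reparametrizing $u_i$ inside $B_i$ we therefore have $u_{i-1}=(q,p)$ and $u_i=(q,p+v)$. The form $v\cdot dq$ is exact on the manifold and is supported in the interior of $B_i$. Hence it has a primitive supported there (for $n=1$ because its integral vanishes).
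\end{proof}

\begin{Lem}\label{noether}
Let $H\subset\CC^{2n}$ be a subvariety of dimension at most $n$. For an open dense set of splittings, the closure of $H$ in projective space does not meet the plane $q=0$ at infinity. For these splittings $q$ is finite on $H$.
\end{Lem}
\begin{proof}
In the hyperplane at infinity $\CC P^{2n-1}$ both sets have dimension at most $n-1$. The group $Sp(2n,\CC)$ acts transitively on $\CC P^{2n-1}$, so a general translate of one set misses the other. Finally, $Sp(2n,\RR)$ is connected and Zariski dense in $Sp(2n,\CC)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{translate}]
Choose derivations $D_1,\dots,D_m$ of $A$ which span $T_xX$ at each $x\in X$, and write $Dh$ for the column $(D_lh)$. Given a splitting and a smooth map $u=(q,p):X\to\RR^{2n}$, let $J$ be the $n\times m$ matrix $(D_lq_i)$ and put $\Delta=\det(JJ^T)$. Thus $\Delta\ne0$ exactly where $q$ is a local diffeomorphism. For $k\in C^\infty(X)$ define
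$$v=\operatorname{adj}(JJ^T)\,J\,(3\Delta k\,D\Delta+\Delta^2Dk),\qquad E(u,k)=(q,p+v).$$
Then $v\cdot dq=d(\Delta^3k)$. Indeed, this is linear algebra where $\Delta\ne0$, and both sides vanish where $\Delta=0$.

The map $E(u,k)$ depends continuously on $u$, $k$ and the splitting in the $C^\infty$ topology. If $u\in A^{2n}$ and $k\in f^2A$, then $v\in fA^n$ and $E(u,k)^*\lambda-u^*\lambda\in dA$.

Apply Lemma \ref{moves} to $y|_{X_1}$. Each of the resulting moves has the form $E(\cdot,k_i)$ with $k_i=h_i/\Delta^3$ smooth and zero on $X_0$. So $k_i/f^2$ is smooth, and $k_i$ is a limit of elements $k_i'\in f^2A$. Applying the operations $E(\cdot,k_i')$ to $y$ one after the other gives $y'$.

If $y$ is finite, then before each operation we perturb its splitting, using Lemma \ref{noether}, so that the current $q$ is finite on $V$. The operation does not change $q$, so its result is again finite.
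\end{proof}

\section{Algebraic correction of nearly Lagrangian immersions}\label{s3}

Fix nonzero real numbers $c_1,\dots,c_b$, where $b\ge0$, and consider the regular closed form
$$\gamma=\sum_j c_j\operatorname{Im}(d\zeta_j/\zeta_j)\quad\text{on }(\CC^*)^b\supset T^b.$$
On $\RR^{2n+2}=\RR^{2n}\times\RR^2$ we call the last two coordinates $t,\tau$, so that $\lambda=p\cdot dq+\tau\,dt$.

In this section $Z$ is a possibly empty algebraic manifold of dimension $n$, and $D$ is a closed smooth manifold containing $Z\times(-1,1)$ as an open subset. We identify $Z$ with $Z\times\{0\}$. We are given a Lagrangian immersion $\hat y:D\to\RR^{2n+2}$, a map $\theta:D\to T^b$ and a function $z$ with
$$\hat y^*\lambda=\theta^*\gamma+dz.$$
We assume that near $Z$ these have the form $\hat y(x,t)=(y_0(x),t,0)$, $\theta=\theta_0(x)$ and $z=z_0(x)$, with $y_0,\theta_0,z_0$ regular on $Z$.

\begin{Prop}\label{twocopies}
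There are an algebraic manifold $X=D_+\sqcup D_-$ with $D_\pm$ closed, a nonsingular algebraic subset $Z_+\subset D_+$, a diffeomorphism $(D,Z)\cong(D_+,Z_+)$, and a regular Lagrangian immersion $y':X\to\RR^{2n+2}$ such that:
\begin{quote}
i) on $D_+$ the map $y'$ is as $C^\infty$-close to $\hat y$ as we wish, and it equals $\hat y$ on $Z_+$;\\
ii) $y'^*\lambda=\theta'^*\gamma+dz'$ with $\theta':X\to(\CC^*)^b$ and $z'$ regular, and $\theta'$ is close to $\theta$ on $D_+$.
\end{quote}
\end{Prop}

The correction rests on the following formula. It is an explicit case of Weinstein's observation [We] that a Lagrangian foliation is locally modeled on a cotangent bundle.

\begin{Lem}\label{quadratic}
Let $\iota:D\to\RR^{2n+2}$ be a smooth map. Let $P$ be a field of Lagrangian subspaces of $\RR^{2n+2}$ over $D$, with orthogonal projections $\pi$. For every section $w$ of $P$,
$$(\iota+w)^*\lambda=\iota^*\lambda+\omega(w,d\iota)+\tfrac12\,\omega\big(w,(d\pi)w\big)+d\big(\iota_p\cdot w_q+\tfrac12w_p\cdot w_q\big).$$
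\end{Lem}
\begin{proof}
Recall that $\omega(u,v)=u_p\cdot v_q-u_q\cdot v_p$. Expanding the left hand side gives the formula with $dw$ in place of $(d\pi)w$. Now $dw=(d\pi)w+\pi\,dw$, and $\omega(w,\pi\,dw)=0$ because $P$ is Lagrangian.
\end{proof}

By a \emph{sheet} we mean a compact open subset of a real algebraic set, all of whose points are nonsingular in the same dimension. We will use the Jacobian criterion [BCR, \S3.3] in this form: a compact open subset of the zero set of a regular section of an algebraic bundle is a sheet, provided the base is nonsingular and the section is transverse to zero along it.

\begin{Lem}\label{double}
Let $D'$ be a sheet of an algebraic set $Y\subset\RR^K$, and let $Z'\subset D'$ be an algebraic set. There is a regular function $u$ on $\RR^K$ with $u=1$ on $Z'$, $u>0$ on $D'$ and $u<0$ on $Y\setminus D'$.
\end{Lem}
\begin{proof}
Let $f\ge0$ be a polynomial with zero set $Z'$. The set $Y\setminus D'$ is closed and semialgebraic, so $1/f$ has polynomial growth on it [BCR, \S2.6]. Hence for some $m$ the function $f\cdot(1+|x|^2)^m$ has a positive lower bound there.

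The Weierstrass theorem on the sphere $\RR^K\cup\{\infty\}$ gives a regular function $\phi$ with $|\phi|<1/2$ on $D'$ and $|\phi|>2$ on $Y\setminus D'$. Take $u=1-f\cdot(1+|x|^2)^m\phi^{2k}$ with $k$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twocopies}]
Embed $D$ in some $\RR^K$ so that near $Z$ it coincides with the algebraic set $Z\times\RR\times\{0\}$. Let $f\ge0$ be a polynomial with zero set $Z$. If a smooth function $\phi$ on $\RR^K$ agrees near $Z$ with a regular function $\phi_0$, then $(\phi-\phi_0)/f^2$ is smooth. So on compact sets $\phi$ is a $C^\infty$-limit of regular functions having the same $2$-jet as $\phi$ along $Z$. All approximations below are of this kind.

\medskip
\noindent\textbf{Step I } We make $D$ a sheet, by a relative version of Nash's argument. Let $\rho\ge0$ be a smooth function near $D$ which vanishes on $D$ and has positive definite normal Hessian. We choose it to be, near $Z$, the sum of the squares of generators of the ideal of $Z\times\RR\times\{0\}$.

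Let $Gr$ be the Grassmannian of orthogonal projections $\Pi$ of rank $K-n-1$. On $\RR^K\times Gr$ consider the equations
$$(1-\Pi)\operatorname{Hess}\rho(x)\,\Pi=0,\qquad \Pi\,\nabla\rho(x)=0.$$
They define a section of $\operatorname{Hom}(\operatorname{im}\Pi,\ker\Pi)\oplus\operatorname{im}\Pi$, which vanishes on the graph of the normal projection of $D$. The section is transverse there. Indeed, the $\Pi$-derivative of the first equation is invertible, and the derivative of the second is the surjection $\delta x\mapsto\operatorname{Hess}\rho(x)\,\delta x$.

Replacing $\rho$ by a regular approximation, we obtain a sheet $D'$ close to this graph. It contains the graph over $Z$, which is a biregular copy of $Z$. Its projection to $\RR^K$ is tangent to $D$ along $Z$. We identify $D'$ with $D$ by nearest point projection.

\medskip
\noindent\textbf{Step II } Extend $\hat y,\theta,z$ to $\RR^K$, as maps to vector spaces which are regular near $Z$. Let $\iota,\theta',z_1$ be regular approximations of them, restricted to $D'$. The regular form
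$$e=\iota^*\lambda-\theta'^*\gamma-dz_1$$
is $C^\infty$-small, and it vanishes on $T_xD'$ for every $x\in Z$.

Let $P_x$ be the Lagrangian subspace nearest to $(\iota_*T_xD')^\perp$, where subspaces are viewed as projection matrices. Being the nearest point is a transverse algebraic condition, so the graph of $P$ is a sheet. On $Z$ we have $P_x=(\iota_*T_xD')^\perp$, which is regular. Replacing $D'$ by this graph, we may assume that $P$ is algebraic.

Now consider the equation
\begin{equation}\label{quad}
e+\omega(w,d\iota)+\tfrac12\,\omega\big(w,(d\pi)w\big)=0\quad\text{in }T_x^*D',\qquad w\in P_x .
\end{equation}
As the approximations improve, its coefficients converge in $C^\infty$, the constant term to zero and the linear term to an isomorphism $P_x\to T_x^*D$. By the implicit function theorem, (\ref{quad}) has a unique small solution $w(x)$. This solution is transverse, tends to zero in $C^\infty$, and vanishes on $Z$.

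Replacing $D'$ by the graph of $w$, we may assume that $w$ is regular. By Lemma \ref{quadratic} the immersion $y'=\iota+w$ satisfies $y'^*\lambda=\theta'^*\gamma+dz'$ with $z'$ regular. In particular it is Lagrangian.

\medskip
\noindent\textbf{Step III } The sheet $D'\subset Y$ still contains a biregular copy $Z'$ of $Z$. Take $u$ from Lemma \ref{double} and put
$$X=\{(x,s)\in Y\times\RR:\ s^2=u(x)\}.$$
This algebraic manifold consists of two copies $D_\pm=\{\pm s>0\}$ of $D'$. Pull back $y',\theta',z'$ to $X$ and let $Z_+=Z'\times\{1\}$.
\end{proof}

\section{Reduction to a bordism problem}\label{s4}

Let $\LL_*(Y)$ be the bordism group of closed manifolds equipped with a map to $Y$ and a stable trivialization of the complexified tangent bundle. Put $\LL_*=\LL_*(\mathrm{pt})$. Since $U(1)$ is connected, two points bound an interval, and so $2=0$ in $\LL_*$.

The differential of a Lagrangian immersion $L\to\CC^n$ trivializes $TL\otimes\CC$. By Eliashberg [El], $\LL_*$ is the unoriented bordism ring of exact Lagrangian immersions introduced by Arnold; see [Au], and [RF] for the non-exact theory.

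A \emph{triple} $(L,y,\theta)$ consists of a Lagrangian immersion $y:L\to\RR^{2n}$ of a closed manifold and a map $\theta:L\to T^b$ such that $y^*\lambda-\theta^*\gamma$ is exact. It defines a class in $\LL_n(T^b)$. We call it \emph{regular} if $L$ is an algebraic manifold and $y$, $\theta$ and some primitive of $y^*\lambda-\theta^*\gamma$ are regular.

\begin{Prop}\label{bordism}
If $(L,y,\theta)$ has the same class in $\LL_n(T^b)$ as a regular triple $(Z,y_0,\theta_0)$, then $y$ can be approximated by regular Lagrangian immersions of algebraic manifolds. If $b=0$, they pull back $\lambda$ to the differential of a regular function.
\end{Prop}

We will use the relative $h$-principle for Legendrian immersions [Gr, \S3.4], [EM, Chapter 16]. It says that a formal Legendrian immersion which is genuine near a closed set is homotopic, relative to that set, to a genuine one.

\begin{proof}
Let $N$ be a bordism with $\partial N=L\sqcup Z$, and let $\theta:N\to T^b$ be the extension, constant along the lines of a collar. Let $t\ge0$ be the collar coordinate. On the collar put $\hat y=(y,t,0)$, respectively $(y_0,t,0)$, and let $z$ be the given primitives, the one on $Z$ being regular.

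The pair $(U,U(n+1))$ is $(2n+2)$-connected. So the trivialization of $TN\otimes\CC$ given by $d\hat y$ on the collar extends over $N$. Equivalently, $d\hat y$ extends to a Lagrangian monomorphism $TN\to\CC^{n+1}$.

We extend $(\hat y,z)$ over the rest of $N$, one simplex of a triangulation at a time, so that $\hat y$ is an immersion into the half-space $\{t>0\}$ and $\hat y^*\lambda=\theta^*\gamma+dz$. Near a simplex we can write $\theta^*\gamma=dh$, and the requirement is that $(\hat y,z+h)$ be a Legendrian immersion. So each extension is provided by the relative $h$-principle.

Let $D$ be the double of $N$. On the second copy of $N$ we use the same $\theta$ and $z$, and compose $\hat y$ with $(t,\tau)\mapsto(-t,-\tau)$, which preserves $\lambda$. We are now in the situation of Section \ref{s3}. The function $t\circ\hat y$ vanishes exactly on $L\sqcup Z$, and it does so transversely.

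Take $X$ and $y'$ from Proposition \ref{twocopies}, and view $X$ as the real locus of a variety on which $y'$ is a morphism. Apply Proposition \ref{translate} with $X_0=D_+$ and $X_1=D_-$, with a function $f$ whose zero set in $X$ is $Z_+$, and with $c$ a large vector in the $t$-direction. We obtain a regular Lagrangian immersion $y''$ which is close to $\hat y$ on $D_+$, has $t=0$ on $Z_+$, and has $t>0$ on $D_-$.

The zero set of $t\circ y''$ is therefore an algebraic manifold close to $L\sqcup Z\subset D_+$. Its part near $Z$ is a graph over $Z$ containing $Z_+$, and so equals $Z_+$. The remaining part $L'$ is a difference of nonsingular algebraic sets of the same dimension. Hence it is an algebraic manifold [BCR, Prop.~3.3.17].

Since $t=0$ on $L'$, the $(q,p)$-component of $y''|_{L'}$ pulls back $p\cdot dq$ to $\theta'^*\gamma$ plus the differential of a regular function. It is the required approximation of $y$.
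\end{proof}

\section{Regular representatives of the bordism classes}\label{s5}

\begin{Prop}\label{represent}
Every class in $\LL_n(T^b)$ is represented by a regular triple.
\end{Prop}

The main step is the following. As usual, $s_n$ is the mod $2$ characteristic class given by the $n$-th power sum of the formal roots of the total Stiefel--Whitney class.

\begin{Prop}\label{generators}
For every odd $n$ such that $n+1$ is not a power of $2$ there are an $n$-dimensional algebraic manifold $X_n$ with $s_n[X_n]\ne0$ and a regular immersion $y:X_n\to\RR^{2n}$ such that $y^*\lambda$ has a regular primitive.
\end{Prop}

Bundles with a fixed homogeneous fiber were used in a similar way by Stolz [St] in spin bordism.

\subsection{The bordism ring}\label{s51}

The theory $\LL_*$ is represented by a Thom spectrum over $U/O$. This spectrum is a wedge of suspensions of the Eilenberg--MacLane spectrum $H\FF$; see [SS] and [Au]. The splitting is also a case of W\"urgler's theorem [W\"u], which asserts it for every commutative ring spectrum with $2=0$. We need two consequences.

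\begin{quote}
a) The map $\LL_*(Y)\to H_*(Y;\FF)$ is onto.

b) The Poincar\'e series of $\LL_*$ is $\prod(1-T^n)^{-1}$, the product being over the odd $n$ for which $n+1$ is not a power of $2$.
\end{quote}

To obtain b), divide the Poincar\'e series $\prod_{i\ge1}(1+T^i)=\prod_{n\text{ odd}}(1-T^n)^{-1}$ of $H^*(U/O;\FF)$ by the series $\prod_{k\ge1}(1-T^{2^k-1})^{-1}$ of the Steenrod algebra.

\subsection{Regular Weinstein maps}\label{s52}

Let $B$ be an algebraic manifold of dimension $d$. We call the pair $(B,r)$ \emph{good} if there is a regular map $\Phi$, from a Zariski neighborhood of $B\times\{0\}$ in $T^*B\times\RR^{2r}$ to $\RR^{2(d+r)}$, such that
$$\Phi^*\lambda=\lambda_{\mathrm{can}}+\lambda+d(\text{regular function}).$$
Such a map is symplectic, and hence a local diffeomorphism.

\begin{Lem}\label{stable}
If $TB\otimes\CC$ is stably trivial and $r\ge d$, then $(B,r)$ is good.
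\end{Lem}
\begin{proof}
Since $d+r\ge2d$ there is a polynomial immersion $j:B\to\RR^{d+r}$. Let $\nu$ be its normal bundle. The bundle $\nu\otimes\CC$ is stably trivial of rank $r\ge d$, hence trivial.

Approximate a symplectic frame of $\nu\otimes\CC$ by regular sections and apply the symplectic Gram--Schmidt process, which uses only rational operations. This gives a regular family of symplectic isomorphisms $F_x=(a_x,b_x):\RR^{2r}\to\nu_x\oplus\nu_x$.

For $(x,\xi)\in T^*B$ and $\zeta\in\RR^{2r}$ put
$$q=j(x)+a_x\zeta,\qquad p=b_x\zeta+\eta,$$
with $\eta\in j_*T_xB$ still to be chosen. Using $b\zeta\cdot dj=0$ and $\eta\cdot a\,d\zeta=0$ we compute
$$p\cdot dq=\Big[\eta\cdot\big(dj+(da)\zeta\big)+\tfrac12\omega\big(F\zeta,(dF)\zeta\big)\Big]+\tfrac12\omega(\zeta,d\zeta)+\tfrac12d(a\zeta\cdot b\zeta).$$
The bracket is a covector on $B$. It is affine in $\eta$, with invertible linear part when $\zeta=0$. Setting it equal to $\xi$ determines $\eta$ as a regular function near $B\times\{0\}$. Finally, $\frac12\omega(\zeta,d\zeta)$ differs from $\lambda$ by the differential of a polynomial.
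\end{proof}

\begin{Lem}\label{product}
If $(B_1,r)$ and $(B_2,r+\dim B_1)$ are good, then $(B_1\times B_2,r)$ is good.
\end{Lem}
\begin{proof}
Let $\Phi_1,\Phi_2$ be the two maps. We may replace $\Phi_1(x,\xi,\zeta)$ by $\e\,\Phi_1(x,\xi/\e^2,\zeta/\e)$, and so assume that $\Phi_1(B_1\times\{0\})$ is close to the origin. Then $\Phi_2\circ(\mathrm{id}_{T^*B_2}\times\Phi_1)$ is defined along the zero section and has the required property.
\end{proof}

Now let $n$ be as in Proposition \ref{generators}, and define $k\ge2$ by $2^k<n<2^{k+1}-1$.

\begin{Cor}\label{base}
There is an algebraic manifold $B$ of dimension $n-2$ such that $(B,2)$ is good, with two algebraic line bundles $\ell_1,\ell_2$ having the following property. If $a=w_1(\ell_1)$ and $b=w_1(\ell_2)$, then $a^{2^k-2}b^{n-2^k}$ is the only monomial in $a,b$ which is nonzero on $[B]$.
\end{Cor}
\begin{proof}
Put $d_i=2^i$ for $1\le i<k$ and $d_k=n-2^k$. By a) for $Y=\RR P^\infty$, there is a closed connected $d_i$-manifold $B_i$ with $TB_i\otimes\CC$ stably trivial, and a line bundle $\mu_i$ on it with $w_1(\mu_i)^{d_i}\ne0$.

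By Benedetti and Tognoli [BT], every closed manifold is diffeomorphic to an algebraic manifold on which every real vector bundle is isomorphic to an algebraic one. So we may take $B_i$ and $\mu_i$ algebraic.

Let $B=B_1\times\dots\times B_k$. Since $d_i\le 2^i=2+d_1+\dots+d_{i-1}$ for all $i$, Lemmas \ref{stable} and \ref{product} show that $(B,2)$ is good.

Put $\ell_1=\mu_1\otimes\dots\otimes\mu_{k-1}$ and $\ell_2=\mu_k$. The value of $a^{2^k-2}b^{n-2^k}$ on $[B]$ is the multinomial coefficient $\binom{2^k-2}{2,4,\dots,2^{k-1}}$, which is odd. The other monomials vanish for dimension reasons.
\end{proof}

\subsection{Bundles with fiber $SU(3)/SO(3)$}\label{s53}

Let $W=\{M\in SU(3):M^T=M\}\cong SU(3)/SO(3)$. It is well known that $W$ is Legendrian in a sphere of $\CC^6$; we need its Cayley transform. Put
$$\zeta_0=\tfrac1{\sqrt3}M_{11},\qquad \zeta=\tfrac1{\sqrt3}\big(M_{22},M_{33},\sqrt2M_{12},\sqrt2M_{13},\sqrt2M_{23}\big).$$
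Then $|\zeta_0|<1$, $|\zeta_0|^2+|\zeta|^2=1$, and
$$\bar\zeta_0\,d\zeta_0+\bar\zeta\cdot d\zeta=\tfrac13\operatorname{tr}(M^{-1}dM)=0.$$
These relations show that the regular map $y_W=q+ip=\zeta/(1-\zeta_0)$ satisfies
\begin{equation}\label{cayley}
\bar y_W\cdot dy_W=d\,\frac1{1-\zeta_0}.
\end{equation}
By (\ref{cayley}), a vector killed by $dy_W$ is killed by $d\zeta_0$, and then by $d\zeta$. So $y_W:W\to\CC^5$ is an immersion. The imaginary part of (\ref{cayley}) gives $p\cdot dq=dz$ with $z=\frac12\big(q\cdot p-\operatorname{Im}\frac1{1-\zeta_0}\big)$.

\begin{proof}[Proof of Proposition \ref{generators}]
Take $B,\ell_1,\ell_2$ from Corollary \ref{base}. Put $\ell_3=\ell_1\otimes\ell_2$ and
$$E=\ell_1\oplus\ell_2\oplus\ell_3,\qquad E'=\bigoplus_{i<j}\operatorname{Hom}(\ell_j,\ell_i).$$
Local unit sections of the $\ell_i$ are unique up to sign. They give local frames of $E$ and $E'$ which are parallel for the connection $\nabla$ defined by orthogonal projection. This connection maps regular sections to regular forms.

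Let $\cW\to B$ be the bundle of symmetric unitary endomorphisms of $E\otimes\CC$ of determinant one. It is an algebraic set. In the frames just described its equations are those of $W$, whose linearization has $5$-dimensional kernel. So $\cW$ is an algebraic manifold.

The diagonal entries $M_{ii}$ are regular functions on $\cW$, and the other entries form a regular section of $E'\otimes\CC$. The formulas above therefore give regular maps $q',p':\cW\to\RR^2$, regular sections $q'',p''$ of $E'$ over $\cW$, and a regular function $z$, with
$$p'\cdot dq'+p''\cdot\nabla q''=dz.$$

Choose a regular section $\sigma$ of $E'$ over $B$ which is transverse to zero, and let $B_0$ be its zero set. For small $\e>0$ put
$$X_n=\{(x,M)\in\cW:\ \sigma(x)=\e\,q''(x,M)\}.$$
By transversality this is an algebraic manifold diffeomorphic to $\cW|_{B_0}$. Its dimension is $(n-2)+5-3=n$. Consider the regular map
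$$\kappa:X_n\to T^*B\times\RR^4,\qquad (x,M)\mapsto\big(x,\ \e\,p''\cdot\nabla\sigma,\ \e q',\ \e p'\big).$$
On $TX_n$ we have $\nabla\sigma=\e\nabla q''$, so $\kappa^*(\lambda_{\mathrm{can}}+\lambda)=\e^2dz$.

We claim that $\kappa$ is an immersion. A vector killed by $d\kappa$ is tangent to a fiber of $\cW$ and is killed by $dq'$ and $dp'$. It is killed by $\nabla q''$ because it is tangent to $X_n$. It is killed by $\nabla p''$ because $\nabla\sigma$ is onto near $B_0$. So it is zero, since $y_W$ is an immersion.

For small $\e$ the image of $\kappa$ lies in the domain of the map $\Phi$ belonging to the good pair $(B,2)$. Then $y=\Phi\circ\kappa$ is the required immersion. We show in Appendix \ref{app} that $s_n[X_n]\ne0$.
\end{proof}

\subsection{The general class}\label{s54}

\begin{proof}[Proof of Proposition \ref{represent}]
By Thom [Th], manifolds of distinct dimensions with nonzero $s$-numbers are algebraically independent in the unoriented bordism ring. So the monomials in the $X_n$ are linearly independent in $\LL_*$, and by b) they form a basis.

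Next, $\LL_*(Y\times S^1)\cong\LL_*(Y)\oplus\LL_{*-1}(Y)$, the second component being the preimage of a regular value in $S^1$. It follows that $\LL_*(T^b)$ is generated over $\LL_*$ by the coordinate subtori, whichever structures their circle factors carry.

We immerse the $j$-th circle by $(q,p)=(\cos\varphi,-2c_j\sin\varphi)$. Then
$$p\,dq=c_j\,d\varphi-d(c_j\sin\varphi\cos\varphi).$$
Thus the product of a monomial in the $X_n$ with a coordinate subtorus is a regular triple. Every class is represented by a disjoint union of such products.
\end{proof}

\begin{proof}[Proof of Theorem \ref{param}]
Write $[y^*\lambda]\in H^1(L;\RR)$ as a real linear combination of integral classes, with nonzero coefficients. This gives $\gamma$ and $\theta$ such that $(L,y,\theta)$ is a triple. If $y^*\lambda$ is exact we take $b=0$. Now apply Propositions \ref{represent} and \ref{bordism}.
\end{proof}

\section{Removal of the extra real points}\label{s6}

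By a \emph{finite model} we mean a smooth irreducible $n$-dimensional variety $V$ with compact real locus, together with a finite morphism $y:V\to\CC^{2n}$ which is a Lagrangian immersion on $V(\RR)$.

\begin{Prop}\label{clean}
Let $n\ge2$. Every regular Lagrangian immersion of a connected algebraic manifold $X$ in $\RR^{2n}$ can be approximated by finite models $(V,y)$ with $y^{-1}(\RR^{2n})=V(\RR)$.
\end{Prop}

The idea of shifting the unwanted points aside and then to infinity is taken from [AK] and [Ba]. We have to carry it out by Lagrangian deformations.

\begin{Lem}\label{shear}
Let $y=(q,p):V\to\CC^{2n}$ be a morphism with $q$ finite, let $F\ne0$ be a real polynomial in $q$, and let $\delta\ne0$. Then
$$y_\delta=\big(q,\ p+\delta\,\nabla(1/F)(q)\big)$$
is finite on $V_F=\{F(q)\ne0\}$, and $y_\delta^*\lambda=y^*\lambda+\delta\,d(1/F(q))$.
\end{Lem}
\begin{proof}
Suppose that $y_\delta(x_k)$ is bounded. Since $q$ is proper, a subsequence of $x_k$ converges to some $x\in V$, and $\nabla F/F^2$ is bounded along it. Near a zero of $F$ the \L ojasiewicz inequality gives $|\nabla F|\ge C|F|^\vartheta$ with $C>0$ and $\vartheta<1$. So $x\in V_F$, and $y_\delta$ is proper.
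\end{proof}

\begin{Lem}\label{model}
For $n\ge1$, every regular Lagrangian immersion $y$ of a connected algebraic manifold $X$ can be approximated by finite models $(V,y')$ with $V(\RR)=X$. Moreover $y'^*\lambda-y^*\lambda$ is the differential of a rational function.
\end{Lem}
\begin{proof}
Let $U$ be a smooth irreducible variety with real locus $X$ on which $y$ is an unramified morphism. Let $A$ be the integral closure of $\RR[y]$ in the function field of $U$. It is the coordinate ring of a normal variety $V'$ on which $y$ is finite. By Zariski's main theorem $U$ is an open subset of $V'$.

Let $f\in A$ be the sum of the squares of generators of the ideal of $V'\setminus U$. It has no zero on $X$. The set $H=y(\{f=0\})$ is a subvariety of $\CC^{2n}$ of dimension less than $n$. Choose a splitting for $H$ as in Lemma \ref{noether}.

Some nonzero real polynomial vanishes on $q(H)$. Going far in a direction where its leading form is nonzero, we find $c\in\RR^{2n}$ such that $q(y(X)+c)$ misses $q(H)$.

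Proposition \ref{translate} with $X_1=X$ gives a finite morphism $y_1:V'\to\CC^{2n}$ which approximates $y+c$ and equals $y$ on $\{f=0\}$. The condition $q(y_1(X))\cap q(H)=\emptyset$ persists for nearby splittings, because $H$ stays away from the plane $q=0$ at infinity. So we may assume in addition that $q\circ y_1$ is finite.

Let $F$ be the sum of the squares of real generators of the ideal of $q(H)$. Then $V=\{F(q\circ y_1)\ne0\}$ contains $X$ and is contained in $\{f\ne0\}\subset U$. Apply Lemma \ref{shear} to $y_1$ with $\delta$ small, and subtract $c$.
\end{proof}

Let $(V,y)$ be a finite model with coordinate ring $A$, and fix a splitting for which $q$ is finite on $V$. We perturb $y$ using the ramification module of $q$ (compare [Is]), that is, the space
$$\cP=\{(h,v)\in A\times A^n:\ dh=v\cdot dq\}.$$
For $(h,v)\in\cP$ small on $V(\RR)$, the map $y_v=(q,p+v)$ is again a finite model, and $y_v^*\lambda=y^*\lambda+dh$.

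\begin{Lem}\label{generic}
Let $z\in A$. There is a finite-dimensional subspace $\cP_0\subset\cP$ such that almost every $(h,v)\in\cP_0$ has the following properties.
\begin{quote}
i) Only finitely many $x\in V\setminus V(\RR)$ have $y_v(x)\in\RR^{2n}$.\\
ii) None of these has $y_v(x)\in y_v(V(\RR))$.\\
iii) None of these has $(z+h)(x)\in\RR$.
\end{quote}
\end{Lem}
\begin{proof}
\textit{Claim: } If $x_1,\dots,x_k\in V$ are distinct points of a fiber $q=q^0$, then evaluation $\cP\otimes\CC\to(\CC^{1+n})^k$ is onto.

Choose $g\in A$ separating these points, and a polynomial $P(T,q)$, monic in $T$, with $P(g,q)=0$. If $G(T,q)$ is a complex polynomial such that $P$ divides $\partial_TG$, then
$$\big(G(g,q),\ \partial_qG(g,q)\big)\in\cP\otimes\CC.$$
Given $r_1,\dots,r_k\in\CC$, Hermite interpolation provides a polynomial $R(T)$ with $R(g(x_l))=r_l$ and $R'=P(T,q^0)\,m(T)$ for some polynomial $m$. Put
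$$G=R(0)+\int_0^TP(T',q)\,m(T')\,dT'.$$
The element defined by $G$ has $h(x_l)=r_l$. The element defined by $(q_j-q_j^0)G$ has $h(x_l)=0$ and $v(x_l)=r_le_j$, where $e_j$ is the $j$-th coordinate vector. This proves the claim.

Surjectivity is a Zariski open condition on $(x_1,\dots,x_k)$. By Noetherianity one finite-dimensional $\cP_0$ therefore serves for all such tuples with $k\le3$.

Let $\Sigma$ be the set of non-real $x\in V$ with $q(x)$ real. It is semialgebraic of dimension at most $n$, as $q$ is finite. For $x\in\Sigma$ the conjugate point $\bar x$ is another point of the same fiber. Applying the claim to $x,\bar x$ and taking real parts, we see that evaluation at $x$ maps $\cP_0$ onto $\CC^{1+n}$. Likewise, if $x'$ is a real point of that fiber, the map $(h,v)\mapsto v(x)-v(x')$ sends $\cP_0$ onto $\CC^n$.

So for fixed $x$ the condition $y_v(x)\in\RR^{2n}$ has real codimension $n$ in $\cP_0$. Together with $(z+h)(x)\in\RR$ it has codimension $n+1$. For fixed $(x,x')$ the condition $y_v(x)=y_v(x')$ has codimension $2n$. The points $x$ and the pairs $(x,x')$ vary in semialgebraic sets of dimension at most $n$, and the lemma follows by counting dimensions.
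\end{proof}

\begin{proof}[Proof of Proposition \ref{clean}]
By Lemmas \ref{model} and \ref{generic} we may start from a finite model $(V,y)$ with $V(\RR)=X$ for which
$$S=y(V\setminus X)\cap\RR^{2n}$$
is finite and disjoint from $y(X)$.

Since $n\ge2$, the complement of $y(X)$ is connected. So there is a Hamiltonian diffeomorphism which fixes $y(X)$ and moves $S$ far away in a $q$-direction. We approximate it on a large ball by a polynomial symplectic automorphism $\Psi$. This is possible by [Tu]. (It also follows from the Trotter formula, since the powers of linear functions span all polynomials and their Hamiltonian flows are polynomial automorphisms.)

Then $q(\Psi(S))$ and $q(\Psi(y(X)))$ are disjoint. After perturbing the splitting, $q\circ\Psi\circ y$ is finite as well. Apply Lemma \ref{shear} to $\Psi\circ y$ with
$$F=\prod_{s\in S}\ \sum_j\big(q_j-q_j(\Psi(s))\big)^2$$
and $\delta$ small. The variety $V_F$ contains $X$ and contains no point of $y^{-1}(S)$.

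For $x\in V_F$ the point $(\Psi\circ y)_\delta(x)$ is real exactly when $y(x)$ is real, and hence only when $x\in X$. So $\Psi^{-1}\circ(\Psi\circ y)_\delta$ is the required approximation.
\end{proof}

\section{Conclusion of the proof of the Main Theorem}\label{s7}

A disjoint union of algebraic manifolds of the same dimension is an algebraic manifold. So it is enough to approximate each component of $L$, and we assume that $L$ is connected.

If $n=1$, then $L$ is close to a nonsingular algebraic curve by Seifert [Se]. A homothety close to the identity restores the enclosed area.

If $n\ge2$, Theorem \ref{param} and Proposition \ref{clean} show that the inclusion of $L$ can be approximated by finite models $(V,y)$ with $y^{-1}(\RR^{2n})=V(\RR)$. For a close approximation $y$ embeds $V(\RR)$. Since $y$ is finite, $y(V)$ is a subvariety of $\CC^{2n}$, and its real locus is $L'=y(V(\RR))$.

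Each point of $L'$ has exactly one preimage in $V$, and $y$ is unramified there. By Nakayama's lemma a finite morphism is a closed immersion over a Zariski neighborhood of such a point. Hence $L'$ is a nonsingular real algebraic set.

In both cases, $L'$ is the graph of a closed $1$-form in a Weinstein neighborhood of $L$. This form is exact, because our approximations preserve the cohomology class of $\lambda$. It is therefore the differential of a $C^\infty$-small function. Pull this function back to the neighborhood and multiply it by a fixed cutoff. With the appropriate sign, its Hamiltonian flow carries $L$ onto $L'$ in time one. \qed

\section{Remarks on the Main Theorem}\label{s8}

\textbf{Remark 1: } \textit{Low dimensions.}\\
By b) of Section \ref{s51} we have $\LL_k=0$ for $1\le k\le4$. So for $n\le4$ the only regular triples needed are products of ellipses, and Proposition \ref{generators} is not used.

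\medskip
\noindent\textbf{Remark 2: } \textit{What the construction does not control.}\\
We obtain no bound on the degree of $L'$, and its complexification may be singular at non-real points. In the smooth category Banecki [Ba] can also prescribe the biregular type of the approximation, in codimension at least two. We do not know whether one can prescribe the algebraic manifold in the exact case of Theorem \ref{param}.

\medskip
\noindent\textbf{Remark 3: } \textit{Other submanifolds and other ambient spaces.}\\
For isotropic submanifolds of dimension less than $n$ the symplectic normal bundle enters the bordism problem, and Section \ref{s5} does not supply all the representatives one would need. In an arbitrary ambient algebraic manifold, approximation by nonsingular algebraic subsets fails already in the smooth category [Be].

\section{An application to Legendrian submanifolds and wave fronts}\label{s9}

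\begin{proof}[Proof of Theorem \ref{leg}]
We may assume that $\Lambda$ is connected. Its projection to $\RR^{2n}$ is a Lagrangian immersion on which $\lambda$ is exact. By Theorem \ref{param} and Lemma \ref{model} it can be approximated by finite models $(V,y)$ with $y^*\lambda=dz$ for a rational function $z$.

Since $V$ is smooth and $dz$ has no poles, $z$ belongs to the coordinate ring of $V$. After adding a constant to $z$, the map $(y,z)$ is a Legendrian embedding of $V(\RR)$ close to $\Lambda$.

A change of splitting lifts to a polynomial contact automorphism of $\RR^{2n+1}$. So we may assume that $q$ is finite. Choose a small $(h,v)$ as in Lemma \ref{generic}. The map $(y_v,z+h):V\to\CC^{2n+1}$ is finite and is a Legendrian embedding on $V(\RR)$. By iii) it takes real values only on $V(\RR)$. As in Section \ref{s7}, the image of $V(\RR)$ is a nonsingular real algebraic set.
\end{proof}

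The \emph{front} of a Legendrian submanifold is its projection to the $(q,z)$-space.

\begin{Cor}
Every closed connected Legendrian submanifold of $\RR^{2n+1}$ is Legendrian isotopic to one whose front is the real zero set of an irreducible polynomial in $(q,z)$, up to a set of dimension less than $n$.
\end{Cor}
\begin{proof}
After a small perturbation, $q$ is a local diffeomorphism at some point. The same then holds for a close approximation given by Theorem \ref{leg}, and $C^1$-close Legendrian embeddings are Legendrian isotopic.

The complexification of the approximation projects to a dense subset of an irreducible hypersurface. The projection is birational, since $p=\partial z/\partial q$. So outside a proper subvariety, the real points of the hypersurface are the images of real points.
\end{proof}

\appendix
\section{The characteristic number of Proposition \ref{generators}}\label{app}

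We keep the notation of Sections \ref{s52} and \ref{s53}, and use cohomology with coefficients in $\FF$. Identify $X_n$ with the total space of $\pi:\cW|_{B_0}\to B_0$. As $\dim B_0<n$, we have $s_n(TX_n)=s_n(T_v)$, where $T_v$ is the tangent bundle along the fibers.

Let $R$ be the real rank $3$ bundle with fiber $\{v\in E_x\otimes\CC:M\bar v=v\}$ at $(x,M)$. Then $R\otimes\CC=\pi^*E\otimes\CC$. Also $\Lambda^3R=\pi^*\Lambda^3E$ is trivial, because $\det M=1$.

The isotropy representation of $SU(3)/SO(3)$ shows that $T_v\oplus\RR\cong\operatorname{Sym}^2R$. If $x_1,x_2,x_3$ are the formal roots of $w(R)$, then $x_1+x_2+x_3=0$, and the roots of $w(\operatorname{Sym}^2R)$ are $0,0,0,x_1,x_2,x_3$. Hence $w(T_v)=w(R)$ and
$$s_n(T_v)=N_n\big(w_2(R),w_3(R)\big),$$
where $N_m(e_2,e_3)$ is the Newton polynomial expressing the $m$-th power sum of three variables with sum zero.

Write $w(E)=1+e_2+e_3$. Its roots are $a,b,a+b$. Since $w(R)^2=w(E)^2$, the classes
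$$u_2=w_2(R)+e_2,\qquad u_3=w_3(R)+e_3$$
have square zero. Therefore
$$s_n(T_v)=N_n+u_2\,\partial_2N_n+u_3\,\partial_3N_n+u_2u_3\,\partial_2\partial_3N_n,$$
where $\partial_i=\partial/\partial e_i$ and all polynomials are evaluated at $(e_2,e_3)$.

Integration over the fiber kills $1,u_2,u_3$ for degree reasons. It sends $u_2u_3$ to the Stiefel--Whitney number $w_2w_3[W]$ of the Wu manifold, which is $1$. Since $E'\cong E$, the submanifold $B_0$ is dual to $e_3$. So
$$s_n[X_n]=\big(e_3\,\partial_2\partial_3N_n\big)[B].$$

We compute this class in the polynomial ring $\FF[a,b]$. With $e(T)=1+e_2T^2+e_3T^3$, Newton's identities read
$$\mathcal N:=\sum_{m\ge1}N_mT^m=\frac{e_3T^3}{e(T)}.$$
It follows that $\partial_2\partial_3\mathcal N=T^5/e(T)^2$, and so
$$e_3^2\,T\,\partial_2\partial_3\mathcal N=\mathcal N^2=\sum_{m\ge1}N_{2m}T^{2m}.$$
As $n$ is odd, this gives $e_3^2\,\partial_2\partial_3N_n=N_{n+1}$. Using $e_3=ab(a+b)$ we obtain
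$$e_3\,\partial_2\partial_3N_n=\frac{a^{n+1}+b^{n+1}+(a+b)^{n+1}}{ab(a+b)}=\sum_{l=1}^{n-1}\Big(1+\binom nl\Big)a^{l-1}b^{n-l-1}.$$

By Corollary \ref{base} only the term $l=2^k-1$ contributes. Hence
$$s_n[X_n]=1+\binom n{2^k-1}.$$
Since $2^k<n<2^{k+1}-1$, one of the $k$ lowest binary digits of $n$ is zero. By Lucas' theorem the binomial coefficient is even, and $s_n[X_n]=1$. \qed

\begin{thebibliography}{BCR}

\bibitem[AK]{AK} S. Akbulut and H. King, \emph{On approximating submanifolds by algebraic sets and a solution to the Nash conjecture}, Invent. Math. 107 (1992), 87--98.

\bibitem[Au]{Au} M. Audin, \emph{Quelques calculs en cobordisme lagrangien}, Ann. Inst. Fourier 35 (1985), 159--194.

\bibitem[Ba]{Ba} J. Banecki, \emph{Optimal embedding dimension in the Nash--Tognoli theorem}, arXiv:2605.22928.

\bibitem[BT]{BT} R. Benedetti and A. Tognoli, \emph{On real algebraic vector bundles}, Bull. Sci. Math. (2) 104 (1980), 89--112.

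\bibitem[Be]{Be} O. Benoist, \emph{On the subvarieties with nonsingular real loci of a real algebraic variety}, Geom. Topol. 28 (2024).

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[El]{El} Y. Eliashberg, \emph{Cobordisme des solutions de relations diff\'erentielles}, S\'eminaire Sud-Rhodanien de G\'eom\'etrie I, Hermann, 1984.

\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem[Gr]{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Is]{Is} G. Ishikawa, \emph{Symplectic and Lagrange stabilities of open Whitney umbrellas}, Invent. Math. 126 (1996), 215--234.

\bibitem[Na]{Na} J. Nash, \emph{Real algebraic manifolds}, Ann. of Math. 56 (1952), 405--421.

\bibitem[RF]{RF} D. Rathel-Fournier, \emph{On cobordism groups of Lagrangian immersions}, arXiv:2409.14651.

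\bibitem[Se]{Se} H. Seifert, \emph{Algebraische Approximation von Mannigfaltigkeiten}, Math. Z. 41 (1936), 1--17.

\bibitem[SS]{SS} L. Smith and R. E. Stong, \emph{Exotic cobordism theories associated with classical groups}, J. Math. Mech. 17 (1968), 1087--1102.

\bibitem[St]{St} S. Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. 136 (1992), 511--540.

\bibitem[Th]{Th} R. Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954), 17--86.

\bibitem[To]{To} A. Tognoli, \emph{Su una congettura di Nash}, Ann. Scuola Norm. Sup. Pisa 27 (1973), 167--185.

\bibitem[Tu]{Tu} D. Turaev, \emph{Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps}, Nonlinearity 16 (2003), 123--135.

\bibitem[We]{We} A. Weinstein, \emph{Symplectic manifolds and their Lagrangian submanifolds}, Adv. Math. 6 (1971), 329--346.

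\bibitem[W\"u]{Wu} U. W\"urgler, \emph{Commutative ring-spectra of characteristic $2$}, Comment. Math. Helv. 61 (1986), 33--45.

\end{thebibliography}
\end{document}
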